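\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Sec}{Sec}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\av}[1]{\langle #1\rangle}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[Stable minimal hypersurfaces]
{Stable Minimal Hypersurfaces in Positively Curved $4$- and $5$-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M^4\to X^5$ be a complete two-sided stable minimal immersion, where $X$
has nonnegative sectional curvature and uniformly positive scalar curvature.
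We prove that $M$ is totally geodesic with vanishing normal Ricci curvature,
without assuming bounded geometry. This settles the one remaining dimension:
the statement was known in ambient dimension at most four and is false from
dimension six on. Nonnegative intermediate Ricci curvature suffices, and the
scalar curvature may decay like $1/\log r$ in dimension five and like $1/r$ in
dimension four. Examples show that both rates are sharp in the exponent. The
proof combines integral gradient estimates under a spectral Ricci bound, a
capacity argument, and an entropy inequality for the heat kernel.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

Consider a two-sided minimal immersion $M^n\to(X^{n+1},\bar g)$, with $M$
connected and complete. Write $\nu$ for its unit normal, $A$ for its second
fundamental form, and
\begin{equation*}
q:=|A|^2+\overline{\Ric}(\nu,\nu)
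\end{equation*}
for the potential of the Jacobi operator. Stability is the inequality
\begin{equation}\label{eq:stability}
\int_M q\phi^2\leq\int_M|\nabla\phi|^2,\qquad \phi\in C_c^\infty(M).
\end{equation}
We ask which ambient curvature conditions force both terms of $q$ to vanish.
For $n=2$, nonnegative Ricci curvature is enough, by the work of
Fischer-Colbrie--Schoen \cite{FCS} and Schoen--Yau \cite{SY82}. In Euclidean
space the cases $n=3,4,5,6$ are treated in \cite{CL,CLMS,Mazet,HLW},
respectively. For $n\leq4$, Shen--Ye \cite{ShenYe} showed that $M$ is compact
if $X$ has uniformly positive bi-Ricci curvature (see also \cite{CMR}).

For $n\geq3$, even positive sectional curvature does not imply $q\equiv0$.
Chodosh--Li--Stryker \cite{CLS} observed this, and proved that rigidity is
restored for $M^3\to X^4$ when
\begin{equation}\label{eq:classical}
\overline{\Sec}\geq0,\qquad \overline R\geq\kappa>0,
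\end{equation}
and $X$ has weakly bounded geometry. Hong--Wang \cite{HW} then dispensed with
the bounded geometry hypothesis. It is also shown in \cite{CLS} that rigidity
under \eqref{eq:classical} fails when $\dim X\geq6$, and dimension five is
singled out there as the critical case. To our knowledge this case has
remained open, even for closed $X$.

Let us explain the difficulty. Since $q\geq0$, the goal is to show that $M$ is
parabolic. Positive scalar curvature should remove two dimensions at large
scales. For $n=3$ one dimension remains, and the proofs in \cite{CLS,HW} detect
this by applying the Gauss--Bonnet theorem or diameter estimates to separating
surfaces. For $n=4$ the separating hypersurfaces are three-dimensional and need
not have bounded size. Moreover, the model $S^2\times\R^2$ is only just
parabolic, so an estimate which loses any power of the radius is of no use.

We prove rigidity in the critical dimension, under hypotheses weaker than
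\eqref{eq:classical}. Write $\overline{\Ric}_{n-1}\geq0$ if
$\sum_{j=2}^n\overline{\Sec}(e_1,e_j)\geq0$ for all orthonormal
$e_1,\dots,e_n$; for $n=3$ this condition is used in \cite{CLS}. Call a function
$\kappa:[0,\infty)\to(0,\infty)$ \emph{admissible} if $\kappa(r)$ is
nonincreasing and $r^2\kappa(r)$ is nondecreasing.

\begin{theorem}\label{thm:main}
Let $n\in\{3,4\}$, let $(X^{n+1},\bar g)$ be a connected Riemannian manifold,
and let $r$ be the distance from a point of $X$. Suppose that
\begin{equation}\label{eq:hypotheses}
\overline{\Ric}_{n-1}\geq0,\qquad \overline R\geq\kappa(r),\qquad
\int_1^\infty\kappa(s)s^{3-n}\dd s=\infty
\end{equation}
for an admissible $\kappa$. Then each complete, connected, two-sided stable
minimal immersion $M^n\to X^{n+1}$ is parabolic, and
\begin{equation*}
A\equiv0,\qquad\overline{\Ric}(\nu,\nu)\equiv0.
\end{equation*}
In particular, this holds whenever $X^5$ satisfies \eqref{eq:classical}.
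\end{theorem}

The case $n=3$, $\overline{\Sec}\geq0$, $\kappa$ constant is
\cite[Theorem~1.1]{HW}. One may also take $\kappa=c/(1+r)$ for $n=3$, and
$\kappa=c/\log(e+r)$ for $n=4$. The rate $1/r$ is mentioned by Munteanu--Wang
\cite{MW} in connection with their parabolicity theorem for three-manifolds of
pointwise positive scalar curvature.

The proof uses only \eqref{eq:stability} and the inequalities
$\Ric_M\geq-\frac34q$ and $R_M+2q\geq\overline R$. From these we derive a lower
bound for the heat kernel of $M$, which for $n=4$ and constant $\kappa$ reads
\begin{equation*}
p_t(x,x)\geq\frac{c\kappa}{t}
\end{equation*}
with $c>0$ universal. The model for this estimate is Gromov's codimension-two
volume growth conjecture for $\Ric\geq0$ and $R\geq1$, proved by Ge \cite{Ge},
Kong--Zhu \cite{KZ}, and Antonelli \cite{Antonelli}; see also Koirala
\cite{Koirala} and, for decaying scalar curvature, Qin \cite{Qin}. We adopt
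Ge's strategy of controlling the entropy of the heat kernel through its Fisher
metric. All of these works assume a pointwise Ricci lower bound. In its absence
the Li--Yau inequality, Gaussian bounds, and volume comparison are not
available, and our main task is to do without them.

There are three ingredients. The first is a weighted $L^6$ estimate for the
logarithmic gradient of a positive function. It combines Bochner's formula with
stability, as in Schoen--Yau \cite{SY76}, and with a divergence identity in the
manner of Gidas--Spruck \cite{GS}; for pointwise Green function estimates under
such hypotheses, see \cite{CCMMR}. The second is a capacity argument which
improves the scale-invariant bound for the Fisher metric near the pole by a
small power. This prevents a logarithmic loss in the entropy. The third is an
$L^2$ form of the Weitzenb\"ock obstruction of \cite{Antonelli,Ge,KZ}: at large
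scales, only two eigenvalues of the Fisher metric matter. Together they give a
Riccati inequality with the exact two-dimensional constant, in which all errors
caused by $q$ are integrable.

One may ask whether the dimension or the decay rate can be pushed further. The
dimension cannot: the product of the example in \cite[Theorem~1.2]{HW} with a
round $S^k$, $k\geq2$, satisfies \eqref{eq:classical} and contains a stable
minimal hypersurface which is not totally geodesic. Our second result concerns
the decay rate.

\begin{theorem}\label{thm:counterexample}
Let $n\in\{3,4\}$ and $\varepsilon\in(0,1)$. There is a complete metric on
$\R^{n+1}$ with $\overline{\Sec}\geq0$ and, for some $c>0$,
\begin{equation}\label{eq:example-decay}
\overline R\geq
\begin{cases}
c(1+r)^{-1-\varepsilon},& n=3,\\
c\bigl(\log(e+r)\bigr)^{-1-\varepsilon},& n=4,
\end{cases}
\end{equation}
which admits a complete, embedded, two-sided stable minimal hypersurface
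$\Sigma\cong\R^n$ with $A\not\equiv0$.
\end{theorem}

The construction starts from a convex graph in $\R^{n+2}$ with a reflection
symmetry whose fixed hypersurface is nonparabolic. We create a little positive
normal curvature near one point, and then apply the local deformation of
\cite{HW}.

\vskip.2cm
Section~\ref{sec:reduction} states the intrinsic heat kernel estimate.
Sections~\ref{sec:gradient}, \ref{sec:pole}, and \ref{sec:obstruction} develop
the three ingredients in turn. Section~\ref{sec:entropy} derives the entropy
inequality, and Section~\ref{sec:main-proof} deduces Theorem~\ref{thm:main}.
The examples are built in Section~\ref{sec:counterexample}.

\section{Hypersurface identities and the intrinsic reduction}
\label{sec:reduction}

\begin{lemma}\label{lem:gauss}
If $\overline{\Ric}_{n-1}\geq0$, then a two-sided minimal immersion
$M^n\to X^{n+1}$ with induced metric $g$ satisfies
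\begin{equation*}
q\geq|A|^2,\qquad \Ric_M\geq-\frac{n-1}{n}\,q\,g,\qquad
R_M+2q=\overline R+|A|^2.
\end{equation*}
\end{lemma}

\begin{proof}
Averaging the hypothesis over the $(n-1)$-element subsets of an orthonormal
basis of $\nu^\perp$ gives $\overline{\Ric}(\nu,\nu)\geq0$. In an orthonormal
frame of $M$, the Gauss equation and minimality yield
\begin{equation*}
\Ric_M(e_1,e_1)=\sum_{j=2}^n\overline{\Sec}(e_1,e_j)-|Ae_1|^2,\qquad
R_M=\overline R-2\overline{\Ric}(\nu,\nu)-|A|^2.
\end{equation*}
Finally, $|Ae_1|^2\leq\frac{n-1}n|A|^2$ because $A$ is trace-free.
\end{proof}

From now through Section~\ref{sec:entropy}, $(M,g)$ is any complete connected
$4$-manifold carrying a smooth function $q\geq0$ such that
\begin{equation}\label{eq:spectral}
\eqref{eq:stability}\text{ holds}\qquad\text{and}\qquad\Ric\geq-\tfrac34\,q\,g.
\end{equation}
Its minimal heat kernel is $p_t(x,y)$, and a dot denotes the derivative in the
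time parameter. Theorem~\ref{thm:main} will follow from the next statement.

\begin{theorem}\label{thm:heat}
There is a universal $c>0$ with the following property. If \eqref{eq:spectral}
holds and
\begin{equation}\label{eq:scalar}
R_M+2q\geq\kappa\bigl(d(o,\cdot)\bigr)
\end{equation}
for a point $o\in M$ and an admissible $\kappa$, then
\begin{equation*}
p_t(o,o)\geq c\,\frac{\kappa(\sqrt t)}{t}\qquad\text{for all }t>0.
\end{equation*}
\end{theorem}

In its proof, $c$ and $C$ denote positive universal constants which may change
from line to line. Condition \eqref{eq:spectral} is invariant under the
rescaling $(g,q)\mapsto(T^{-1}g,Tq)$. By \emph{standard cutoffs} we mean
$\psi_j=\min\{1,(2-d(o,\cdot)/j)_+\}$. They have compact support, increase to
$1$, and satisfy $|\nabla\psi_j|\leq1/j$. In particular
$H^1(M)=H^1_0(M)$, and \eqref{eq:stability} holds for all $\phi\in H^1(M)$.

\section{Integral gradient estimates}\label{sec:gradient}

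For a smooth function $h>0$ on $M$, put
\begin{equation*}
\ell=\log h,\qquad b=|\nabla\ell|^2,\qquad
\sigma=\frac{\Delta h}{h}=\Delta\ell+b,\qquad Z=|\nabla^2\ell|+b.
\end{equation*}
At each point choose a unit vector $e$ with $\nabla\ell=\sqrt b\,e$. Write
$\nabla_e\nabla\ell=\xi e+\tau$ with $\tau\perp e$, and let $\eta$ and $S$ be
the trace and the trace-free part of $\nabla^2\ell|_{e^\perp}$. Then
\begin{equation}\label{eq:decomposition}
\begin{gathered}
|\nabla^2\ell|^2=\xi^2+2|\tau|^2+\tfrac13\eta^2+|S|^2,\\
\Delta\ell=\xi+\eta,\qquad \nabla b=2\sqrt b\,(\xi e+\tau).
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:elliptic}
Let either $m=h$, or $m=(h/\theta)(1+h/\theta)^{-11/10}$ for a constant
$\theta>0$. For every compactly supported Lipschitz $\psi\geq0$,
\begin{equation}\label{eq:elliptic}
\int m\psi^6\bigl(b^3+b|\nabla^2\ell|^2+qb^2\bigr)
\leq C\int m\bigl(|\nabla\psi|^6+\psi^6|\sigma|^3\bigr).
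\end{equation}
\end{lemma}

\begin{proof}
Regard $\log m$ as a function of $\ell$, and let $a$ and $a'$ be its first two
derivatives. For the first weight, $a=1$ and $a'=0$. For the second, with
$z=\theta/(h+\theta)\in(0,1)$,
\begin{equation*}
a=\frac{11z-1}{10},\qquad a'=-\frac{11}{10}z(1-z).
\end{equation*}
The quantity $P:=1+8a-2a^2+8a'$ equals $7$ in the first case and
$(9+22z+319z^2)/50$ in the second. Thus in both cases
\begin{equation}\label{eq:weight}
|a|\leq1,\qquad|a'|\leq1,\qquad P\geq\tfrac9{50}.
\end{equation}

Set $\mathrm d\omega=m\psi^6b\dd V$. Let $\mathcal E$ stand for any quantity
bounded in absolute value by
\begin{equation*}
C\int m\bigl(\psi^6|\sigma|\,bZ+\psi^5|\nabla\psi|\,b^{3/2}Z
+\psi^4|\nabla\psi|^2b^2\bigr).
\end{equation*}
Since $b^2\leq bZ\leq(bZ^2)^{2/3}$ and $b^{3/2}Z\leq(bZ^2)^{5/6}$, Young's
inequality gives, for every $\delta>0$,
\begin{equation}\label{eq:error}
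|\mathcal E|\leq\delta\int Z^2\dd\omega
+C_\delta\int m\bigl(|\nabla\psi|^6+\psi^6|\sigma|^3\bigr).
\end{equation}

Bochner's formula reads
\begin{equation*}
\tfrac12\Delta b=|\nabla^2\ell|^2+\nabla\ell\cdot\nabla\sigma-2b\xi
+\Ric(\nabla\ell,\nabla\ell).
\end{equation*}
Integrate it against $\mathrm d\omega$, and integrate by parts in the terms
containing $\Delta b$ and $\nabla\sigma$. The latter becomes
$-\int\sigma\Div(m\psi^6b\nabla\ell)=\mathcal E$. By \eqref{eq:spectral},
\begin{equation}\label{eq:bochner}
\int\Bigl(|\nabla^2\ell|^2+2\xi^2+2|\tau|^2+(a-2)b\xi\Bigr)\dd\omega
\leq\frac34\int qb\dd\omega+\mathcal E.
\end{equation}
Stability with $\phi=\psi^3\sqrt m\,b$ gives
\begin{equation}\label{eq:tested}
\int qb\dd\omega\leq
\int\Bigl(\bigl(2\xi+\tfrac a2b\bigr)^2+4|\tau|^2\Bigr)\dd\omega+\mathcal E.
\end{equation}
The divergence theorem for $\frac{7+4a}{24}\,m\psi^6b^2\nabla\ell$ gives
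\begin{equation}\label{eq:divergence}
\int\Bigl(\frac{7+4a}{24}\bigl((a-1)b^2+4b\xi\bigr)+\frac{a'}6b^2\Bigr)
\dd\omega=\mathcal E.
\end{equation}

Insert \eqref{eq:tested} into \eqref{eq:bochner} and add
\eqref{eq:divergence}. As $\eta=\sigma-b-\xi$ and $|\sigma|\leq2Z$, we may
replace $\eta^2$ in \eqref{eq:decomposition} by $(b+\xi)^2$ at the cost of
another term $\mathcal E$. The resulting coefficients of $\xi^2$, $b\xi$, and
$b^2$ are $\frac13$, $-\frac{1-a}6$, and $\frac{2+6a-a^2+8a'}{48}$. Completing
the square,
\begin{equation*}
\int\Bigl(\frac13\Bigl(\xi-\frac{1-a}4b\Bigr)^2+|\tau|^2+|S|^2
+\frac P{48}b^2\Bigr)\dd\omega\leq\mathcal E.
\end{equation*}
By \eqref{eq:weight}, the integrand is at least $cZ^2-C\sigma^2$. Hence
$\int Z^2\dd\omega\leq\mathcal E$. Now \eqref{eq:error} bounds the first two
terms in \eqref{eq:elliptic}, and \eqref{eq:tested} bounds the third.
\end{proof}

To apply this to the heat kernel we need a bound for $\sigma=\dot p/p$. Recall
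that a positive solution $h$ of the heat equation satisfies
\begin{equation}\label{eq:parabolic-bochner}
(\partial_t-\Delta)(hb)=-2h\Gamma,\qquad
\Gamma:=|\nabla^2\ell|^2+\Ric(\nabla\ell,\nabla\ell).
\end{equation}

\begin{lemma}\label{lem:parabolic}
For all $x\in M$ and $t>0$, the function $p=p_t(x,\cdot)$ satisfies
\begin{equation}\label{eq:moments}
\int p=1,\qquad \int p\,d(x,\cdot)\leq C\sqrt t,\qquad
\int p\,|\dot p/p|^4\leq Ct^{-4}.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: Fisher information.}
Take $h=p$, so that $\int h\leq1$. For a standard cutoff $\psi=\psi_j$, put
$I(t)=\int\psi^4hb$. In this step $\mathcal E$ denotes a quantity bounded by
$C\int h(\psi^3|\nabla\psi|Z^{3/2}+\psi^2|\nabla\psi|^2Z)$. We use
\eqref{eq:parabolic-bochner}, stability with the Lipschitz function
$\psi^2\sqrt{hb}$, and the divergence theorem for $\psi^4hb\nabla\ell$:
\begin{gather*}
-\tfrac12I'\geq\int\psi^4h\bigl(|\nabla^2\ell|^2-\tfrac34qb\bigr)+\mathcal E,\\
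\int\psi^4hqb\leq\int\psi^4h\bigl((\xi+\tfrac12b)^2+|\tau|^2\bigr)+\mathcal E,\\
\int\psi^4hb(b+3\xi+\eta)=\mathcal E.
\end{gather*}
By \eqref{eq:decomposition},
\begin{align*}
&|\nabla^2\ell|^2-\tfrac34\bigl((\xi+\tfrac12b)^2+|\tau|^2\bigr)
+\tfrac14b(b+3\xi+\eta)\\
&\qquad=\tfrac14\xi^2+\tfrac54|\tau|^2+|S|^2+\tfrac1{12}\eta^2
+\tfrac1{16}(b+2\eta)^2\geq cZ^2.
\end{align*}
Absorbing $\mathcal E$ with Young's inequality, we find
\begin{equation*}
I'\leq-c\int\psi^4hZ^2+Cj^{-4}\leq-cI^2+Cj^{-4}.
\end{equation*}
ODE comparison gives $I\leq C/t+Cj^{-2}$. Integrate the first inequality in
time and let $j\to\infty$. Since $|\sigma|\leq2Z$,
\begin{equation}\label{eq:fisher}
\int\frac{|\nabla p|^2}{p}\leq\frac Ct,\qquad
\int_{t/2}^{t}\int\frac{\dot p_s^2}{p_s}\dd s\leq\frac Ct.
\end{equation}

\smallskip\noindent\emph{Step 2: Mass and first moment.}
As in Nash \cite{Nash}, the bound $\int|\nabla p|\leq Ct^{-1/2}$ and the heat
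equation imply
\begin{equation*}
\Bigl|\int p\phi-\phi(x)\Bigr|\leq C\sqrt t\,\|\nabla\phi\|_\infty
\end{equation*}
for compactly supported Lipschitz $\phi$. Taking first $\phi=\psi_j$ and then
$\phi=(j-d(x,\cdot))_+$, and letting $j\to\infty$, proves the first two claims.

\smallskip\noindent\emph{Step 3: The time derivative.}
Let $N_k(t)=\int|\dot p|^kp^{1-k}$ for $k=2,4$. Both $p$ and $\dot p$ lie in
$L^2$ and evolve by the heat semigroup, so H\"older's inequality shows that
$N_k$ is nonincreasing. Thus \eqref{eq:fisher} gives $N_2(t)\leq Ct^{-2}$, for
every choice of the pole $x$. The semigroup law gives
$\ddot p_{2t}(x,y)=\int\dot p_t(x,z)\dot p_t(z,y)\dd z$, and therefore
\begin{equation*}
\frac{\ddot p_{2t}(x,y)^2}{p_{2t}(x,y)}\leq
\int\frac{\dot p_t(x,z)^2}{p_t(x,z)}\,\frac{\dot p_t(z,y)^2}{p_t(z,y)}\dd z
\end{equation*}
by Cauchy--Schwarz. It follows that $\int\ddot p^2/p\leq Ct^{-4}$.

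Choose $\zeta\in C_c^\infty((t/4,2t))$ with $0\leq\zeta\leq1$, $\zeta=1$ on
$[t/2,t]$, and $|\zeta'|\leq C/t$. For fixed $y$, multiply the identity
$\partial_s(p\sigma^3)=3\sigma^2\ddot p-2p\sigma^4$ by $\zeta^4$ and integrate
in time. Young's inequality yields
\begin{equation*}
\int\zeta^4p\sigma^4\dd s\leq
C\int\Bigl(\zeta^4\frac{\ddot p^2}{p}+|\zeta'|^4p\Bigr)\dd s.
\end{equation*}
Integration in $y$ gives $\int_{t/2}^tN_4\leq Ct^{-3}$, and monotonicity gives
$N_4(t)\leq Ct^{-4}$.
\end{proof}

Set $\mu_s=p_s(o,\cdot)$. When $h=p_t(x,y)$ is viewed as a function of both
points, spatial derivatives are taken in $x$, and $q$ is evaluated at $x$. The
\emph{Fisher metric} and its trace are
\begin{equation*}
F_t(x)=\int p_t(x,y)\,d\ell\otimes d\ell\dd y,\qquad
W_t(x)^2=\int p_t(x,y)\,b\dd y.
\end{equation*}
The function $W_t:M\to[0,\infty]$ is lower semicontinuous by Fatou's lemma. The
next result shows that it is finite, and hence $F_t$ is defined, almost
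everywhere.

\begin{corollary}\label{cor:kernel}
For $s>0$,
\begin{equation}\label{eq:mu}
\int\mu_s|\nabla\log\mu_s|^6\leq Cs^{-3},\qquad\int q\mu_s\leq Cs^{-1}.
\end{equation}
For $t>0$ and every nonnegative locally Lipschitz $\psi\in W^{1,6}(M)$,
\begin{equation}\label{eq:L6}
\begin{split}
\int\psi^6W_t^6
&\leq\iint\psi(x)^6p_t(x,y)\bigl(b^3+b|\nabla^2\ell|^2+qb^2\bigr)\dd x\dd y\\
&\leq C\int\bigl(|\nabla\psi|^6+t^{-3}\psi^6\bigr).
\end{split}
\end{equation}
\end{corollary}

\begin{proof}
The first estimate follows from Lemma~\ref{lem:elliptic} with $m=h=\mu_s$ and
standard cutoffs, together with \eqref{eq:moments}. The second is stability
with $\phi=\sqrt{\mu_s}$. The first inequality in \eqref{eq:L6} is Jensen's.
For the other, apply Lemma~\ref{lem:elliptic} with $m=h=p_t(\cdot,y)$ and the
cutoff $\psi\psi_j$, integrate in $y$ using \eqref{eq:moments}, and let
$j\to\infty$.
\end{proof}

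\section{The Fisher metric near the pole}\label{sec:pole}

For $s\leq t$, the choice $\psi^6=\mu_s$ in \eqref{eq:L6} gives
$\int\mu_sW_t^2\leq C/s$. We will have to integrate this quantity down to
$s=0$, so a better exponent is required. It comes from the second weight in
Lemma~\ref{lem:elliptic}.

\begin{proposition}\label{prop:pole}
For $0<s\leq t$,
\begin{equation*}
\int\mu_sW_t^2\leq\frac Ct\Bigl(\frac ts\Bigr)^{29/30}.
\end{equation*}
\end{proposition}

\begin{proof}
Rescale so that $t=1$. Fix $\lambda>0$, let $U$ be the open set
$\{W_1>\lambda\}$, and write $\|\phi\|^2=\int(|\nabla\phi|^2+\phi^2)$.

\smallskip\noindent\emph{Step 1: A capacity estimate.}
We claim that if $E\subset U$ is open and $\phi\in H^1(M)$ equals $1$ on $E$,
then
\begin{equation}\label{eq:capacity}
\Vol(E)\leq C\lambda^{-60/29}\|\phi\|^2.
\end{equation}
It suffices to bound $v:=\int\chi$ for $\chi\in C_c^\infty(E)$ with
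$0\leq\chi\leq1$. Suppose that $\rho>0$ satisfies
\begin{equation}\label{eq:rho}
v>\rho^2\|\phi\|^2.
\end{equation}
Then $\rho<1$, since $v\leq\|\phi\|^2$. We show that
$\rho\leq C\lambda^{-30/29}$, which implies the claim.

Fix a smooth nonincreasing function $\Psi$ equal to $1$ on $(-\infty,\frac12]$
and to $0$ on $[1,\infty)$. Since $\chi$ has compact support, the functional
\begin{equation*}
h\longmapsto\|h\|^2+2\rho^{-2}\int\chi\Psi(h)
\end{equation*}
has a minimizer in $H^1(M)$. By truncation and elliptic regularity, the
minimizer $h$ is smooth, takes values in $[0,1]$, and solves
\begin{equation}\label{eq:EL}
(1-\Delta)h=-\rho^{-2}\chi\Psi'(h)\geq0.
\end{equation}
Comparison with $\phi$ and \eqref{eq:rho} give $\int_{\{h\leq1/2\}}\chi<v/2$.
Hence
\begin{equation}\label{eq:half}
\Vol\bigl(U\cap\{h>\tfrac12\}\bigr)\geq v/2,
\end{equation}
and $h>0$ by the strong maximum principle. The operator $(1-\Delta)^{-1}$ is a
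contraction on $L^1$, and $\Psi'(h)=0$ where $h\leq\frac12$. Thus \eqref{eq:EL}
implies
\begin{equation*}
\int h\leq C\rho^{-2}v,\qquad
|\sigma|=\frac{|\Delta h|}h\leq1+C\rho^{-2}\chi\mathbf 1_{\{h>1/2\}}.
\end{equation*}

Let $m$ be the second weight of Lemma~\ref{lem:elliptic}, with
$\theta=\rho^2/4$. Then $m\leq h/\theta$ everywhere, and $m\leq\rho^{1/5}$ on
$\{h>\frac12\}$. As $m$ is integrable, we may use standard cutoffs in
\eqref{eq:elliptic} and pass to the limit:
\begin{equation*}
\int m|\nabla\log h|^6\leq C\int m|\sigma|^3
\leq C\bigl(\rho^{-4}+\rho^{1/5}\rho^{-6}\bigr)v\leq C\rho^{-29/5}v.
\end{equation*}
The function $\psi=\min\{1,(h/\theta-1)_+\}$ equals $1$ on $\{h>\frac12\}$. It
satisfies $\psi^6\leq h/\theta$ and $|\nabla\psi|^6\leq Cm|\nabla\log h|^6$,
because $m\geq c$ where $\theta\leq h\leq2\theta$. By \eqref{eq:half} and
\eqref{eq:L6},
\begin{equation*}
\tfrac12\lambda^6v\leq\int\psi^6W_1^6
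\leq C\int\bigl(|\nabla\psi|^6+\psi^6\bigr)\leq C\rho^{-29/5}v.
\end{equation*}
This is the required bound for $\rho$.

\smallskip\noindent\emph{Step 2: Truncation.}
We use Maz'ya's dyadic truncation \cite{Mazya}. Let $\phi=\sqrt{\mu_s}$, so
that $\|\phi\|^2\leq C/s$ by \eqref{eq:mu}. For $k\in\mathbb Z$, the function
$\phi_k=\min\{1,(2^{-k}\phi-1)_+\}$ equals $1$ on
$E_k=U\cap\{\phi>2^{k+1}\}$, and $\sum_k4^k\|\phi_k\|^2\leq C\|\phi\|^2$. By
\eqref{eq:capacity},
\begin{equation*}
\int_{\{W_1>\lambda\}}\mu_s\leq C\sum_k4^k\Vol(E_k)
\leq Cs^{-1}\lambda^{-60/29}.
\end{equation*}
Since $60/29>2$, we conclude that
\begin{equation*}
\int\mu_sW_1^2\leq\int_0^\infty2\lambda
\min\bigl\{1,Cs^{-1}\lambda^{-60/29}\bigr\}\dd\lambda\leq Cs^{-29/30}.
\qedhere
\end{equation*}
\end{proof}

\section{The scalar curvature obstruction}\label{sec:obstruction}

Three almost parallel orthonormal one-forms on a $4$-manifold determine a
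fourth by the Hodge star, and Bochner's formula for all four then bounds the
scalar curvature. This is the mechanism of Antonelli's Hodge obstruction
\cite{Antonelli}; related arguments appear in \cite{Ge,KZ}. The version below
requires no almost orthonormality.

\begin{lemma}\label{lem:obstruction}
Assume that $R_M+2q\geq0$. Let $\alpha$ be a one-form of class $H^1$ on $M$
with values in a separable real Hilbert space, and let $s_1\geq\dots\geq s_4$
be its pointwise singular values. Then
\begin{equation*}
\int(R_M+2q)(s_3^2+s_4^2)\leq C\int|\nabla\alpha|^2.
\end{equation*}
\end{lemma}

\begin{proof}
All norms are Hilbert--Schmidt norms, for which singular values are
$1$-Lipschitz. By density and Fatou's lemma, we may assume that $\alpha$ is
smooth, compactly supported, and $\R^K$-valued, provided the constants do not
depend on $K$.

For a linear map $\R^4\to\R^K$, let $\Pi_r$ replace each singular value $s_i$
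by $\min\{s_i,r\}$. This is the nearest point projection onto the convex set of
maps of operator norm at most $r$. It is therefore $1$-Lipschitz in the map,
and it is $2$-Lipschitz in $r$. Put $\beta=\Pi_{s_3}\alpha$. Define a
$\Lambda^3\R^K$-valued one-form $\gamma$ by
\begin{equation*}
\gamma(e_1)=s_3^{-2}\,\beta(e_2)\wedge\beta(e_3)\wedge\beta(e_4)
\end{equation*}
for every oriented orthonormal basis, with $\gamma=0$ where $s_3=0$. If $M$ is
not orientable, $\gamma$ is twisted by the flat orientation line bundle, which
does not affect what follows.

Since $|\beta|\leq2s_3$, the quantities $\beta$, $\gamma$, and
$f=(s_3^2+s_4^2)^{1/2}$ are Lipschitz functions of $\alpha$ with universal
constants. The construction commutes with parallel transport, so
\begin{equation*}
|\nabla\beta|+|\nabla\gamma|+|\nabla f|\leq C|\nabla\alpha|
\qquad\text{almost everywhere}.
\end{equation*}
In an orthonormal eigenbasis of $\alpha^*\alpha$,
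\begin{equation*}
\beta^*\beta=\operatorname{diag}(s_3^2,s_3^2,s_3^2,s_4^2),\qquad
\gamma^*\gamma=\operatorname{diag}(s_4^2,s_4^2,s_4^2,s_3^2),
\end{equation*}
and thus $\beta^*\beta+\gamma^*\gamma=f^2g$. Every compactly supported
Lipschitz vector field $V$ satisfies
\begin{equation*}
\int\Ric(V,V)=\int\bigl((\Div V)^2-\tr(\nabla V\circ\nabla V)\bigr)
\leq C\int|\nabla V|^2.
\end{equation*}
Summing over the components of $\beta$ and $\gamma$ gives
$\int R_Mf^2\leq C\int|\nabla\alpha|^2$. Stability gives
$\int qf^2\leq\int|\nabla f|^2\leq C\int|\nabla\alpha|^2$, and the lemma
follows.
\end{proof}

\section{The entropy inequality}\label{sec:entropy}

Assume now the hypotheses of Theorem~\ref{thm:heat}, and set
\begin{equation*}
t_0=\min\{1/2,\,1/\kappa(1)\}.
\end{equation*}
For $0<t<1$, the function $\mu_{1-t}(x)p_t(x,y)$ is a probability density on
$M\times M$ whose $y$-marginal is $\mu_1$. Denote the corresponding conditional
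and total averages by
\begin{equation*}
\av f_{t,y}=\frac1{\mu_1(y)}\int f\,\mu_{1-t}(x)p_t(x,y)\dd x,\qquad
\av f_t=\int\av f_{t,y}\,\mu_1(y)\dd y.
\end{equation*}
With $\ell=\log p_t(x,y)$ and $b=|\nabla\ell|^2$ as before, define
\begin{equation*}
J_y(t)=\av b_{t,y},\qquad J(t)=\av b_t=\int\mu_{1-t}W_t^2.
\end{equation*}
We abbreviate $\mu=\mu_{1-t}$ and $p=p_t$. For $t\leq\frac12$,
Corollary~\ref{cor:kernel} with $\psi^6=\mu$ gives
\begin{equation}\label{eq:averages}
\av{b^3+b|\nabla^2\ell|^2+qb^2}_t\leq Ct^{-3},\qquad
\av{|\nabla\log\mu|^6+q}_t\leq C.
\end{equation}
By H\"older's inequality,
\begin{equation}\label{eq:rough}
J(t)\leq Ct^{-1},\qquad
\av{qb}_t\leq\av q_t^{1/2}\av{qb^2}_t^{1/2}\leq Ct^{-3/2}.
\end{equation}
The last bound is smaller than the scale-invariant size $t^{-2}$. This is why
the negative part of the Ricci curvature does not disturb the sharp constants
below.

\begin{lemma}\label{lem:evolution}
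For almost every $y$, the function $J_y$ is locally absolutely continuous on
$(0,\frac12]$, and
\begin{equation*}
J_y'\leq-2\av{|\nabla^2\ell|^2}_{t,y}+\tfrac32\av{qb}_{t,y}.
\end{equation*}
The same holds for $J$, with total averages.
\end{lemma}

\begin{proof}
Since $\partial_t\mu=-\Delta\mu$, equation \eqref{eq:parabolic-bochner} gives
\begin{equation*}
\frac{d}{dt}\int\psi_j\mu pb\dd x
=-2\int\psi_j\mu p\,\Gamma\dd x+\int\nabla\psi_j\cdot Y\dd x,
\end{equation*}
where $Y=pb\nabla\mu-\mu\nabla(pb)$ satisfies
\begin{equation*}
|Y|\leq\mu p\bigl(b|\nabla\log\mu|+b^{3/2}+2b^{1/2}|\nabla^2\ell|\bigr).
\end{equation*}
By \eqref{eq:averages}, \eqref{eq:rough}, and Fubini's theorem, the following
holds for almost every $y$ and all integers $k\geq3$: $J_y(1/k)$ is finite, and
$|Y|$ and $\mu pqb$ are integrable on $M\times[\frac1k,\frac12]$. Since
$\Gamma+\frac34qb\geq|\nabla^2\ell|^2\geq0$, we may integrate in time and let
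$j\to\infty$ by monotone convergence. This gives
\begin{equation*}
J_y(t)+2\int_{1/k}^t\av\Gamma_{s,y}\dd s=J_y(1/k),\qquad
\tfrac1k\leq t\leq\tfrac12,
\end{equation*}
which proves the claim for $J_y$. Integrating the identity against $\mu_1$
proves it for $J$.
\end{proof}

Below the curvature scale $t_0$ we use a four-dimensional bound. We prove it
for each $y$ separately, since the small-time behavior of the heat kernel need
not be uniform on $M$.

\begin{lemma}\label{lem:small}
For $0<t\leq\frac12$,
\begin{equation*}
\int\bigl(J_y(t)-2/t\bigr)_+\,\mu_1(y)\dd y\leq Ct^{-1/2}.
\end{equation*}
\end{lemma}

\begin{proof}
Put $\sigma_y=\dot p_1(o,y)/p_1(o,y)$. The semigroup law gives
$\av{\dot p/p}_{t,y}=\sigma_y$, so $\av{\Delta\ell}_{t,y}=\sigma_y-J_y$.
Expanding $|\nabla^2\ell+g/(2t)|^2\geq0$ gives
$|\nabla^2\ell|^2\geq-t^{-1}\Delta\ell-t^{-2}$. By Lemma~\ref{lem:evolution},
\begin{equation*}
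(t^2J_y)'\leq2+2t\sigma_y+\tfrac32t^2\av{qb}_{t,y}.
\end{equation*}
Fatou's lemma and \eqref{eq:rough} show that $\liminf_{t\to0}t^2J_y(t)=0$ for
almost every $y$. For such $y$,
\begin{equation*}
J_y(t)-\frac2t\leq|\sigma_y|+\frac{3}{2t^2}\int_0^ts^2\av{qb}_{s,y}\dd s.
\end{equation*}
The right side is nonnegative, and its integral against $\mu_1$ is at most
$Ct^{-1/2}$ by \eqref{eq:moments} and \eqref{eq:rough}.
\end{proof}

Above the curvature scale, the leading term $2/t$ drops to $1/t$.

\begin{proposition}\label{prop:large}
We have
\begin{equation*}
\int_{t_0}^1J(t)\dd t\leq\log\frac1{t_0}+C.
\end{equation*}
\end{proposition}

\begin{proof}
Proposition~\ref{prop:pole} gives $J(t)\leq C(1-t)^{-29/30}$ on $[\frac12,1)$,
so this interval contributes at most $C$. It remains to treat $t_0<t<\frac12$,
in which case $t_0=1/\kappa(1)$. Put $D=\av{|\nabla^2\ell|^2}_t$. We claim that
\begin{equation}\label{eq:two-dimensional}
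2D\geq J^2-Ct^{-2}(t_0/t)^{1/4}.
\end{equation}
In proving this we may assume $2D\leq J^2$, so that $D\leq Ct^{-2}$.

Let $\lambda_1\geq\dots\geq\lambda_4\geq0$ be the eigenvalues of $F_t$. Regard
$\alpha=\sqrt{\mu p}\,d\ell$ as a one-form in $x$ with values in
$L^2(M,\mathrm dy)$. Then $\alpha^*\alpha=\mu F_t$, and by \eqref{eq:averages},
\begin{equation*}
\int|\nabla\alpha|^2\leq
C\av{|\nabla^2\ell|^2+b^2+b|\nabla\log\mu|^2}_t\leq Ct^{-2}.
\end{equation*}
For $L\geq1$, admissibility gives $R_M+2q\geq\kappa(L)\geq(t_0L^2)^{-1}$ on
$B_L(o)$. Lemma~\ref{lem:obstruction} therefore yields
\begin{equation*}
\int_{B_L(o)}\mu(\lambda_3+\lambda_4)\leq CL^2t_0t^{-2}.
\end{equation*}
The complement of $B_L(o)$ has $\mu$-mass at most $C/L$ by \eqref{eq:moments}.
Since $\int\mu W_t^6\leq Ct^{-3}$, it contributes at most $CL^{-2/3}t^{-1}$ to
the same integral. We let the radius depend on $t$, as in \cite{Qin}. The
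choice $L=(t/t_0)^{3/8}$ gives
\begin{equation}\label{eq:deficit}
\delta:=\int\mu(\lambda_3+\lambda_4)\leq Ct^{-1}(t_0/t)^{1/4}.
\end{equation}

The functions $\int_{B_j(o)}p_t(x,y)\dd y$ solve the heat equation and increase
to $1$, so their Hessians tend to zero by interior estimates. Since $D$ and $J$
are finite, $\nabla^2p=p(\nabla^2\ell+d\ell\otimes d\ell)$ is integrable in $y$
for almost every $x$. At such points,
\begin{equation*}
\int p\,\nabla^2\ell\dd y=-F_t.
\end{equation*}
By Cauchy--Schwarz,
\begin{equation*}
2D\geq2\int\mu|F_t|^2\geq\int\mu(\lambda_1+\lambda_2)^2
\geq(J-\delta)^2\geq J^2-2J\delta.
\end{equation*}
Together with \eqref{eq:rough} and \eqref{eq:deficit}, this proves
\eqref{eq:two-dimensional}.

Now combine Lemma~\ref{lem:evolution}, \eqref{eq:rough}, and
\eqref{eq:two-dimensional}. Since $2tJ-t^2J^2\leq1$,
\begin{equation*}
(t^2J)'\leq1+C(t_0/t)^{1/4}+Ct^{1/2}.
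\end{equation*}
Integrating from $t_0$, where $t_0^2J(t_0)\leq Ct_0$, we obtain
\begin{equation*}
J(t)\leq\frac1t+\frac Ct\Bigl(\frac{t_0}t\Bigr)^{1/4}+\frac{C}{\sqrt t}.
\end{equation*}
The last two terms have integral at most $C$ over $(t_0,\frac12)$.
\end{proof}

The following entropy inequality turns these estimates into a lower bound for
the heat kernel.

\begin{lemma}\label{lem:entropy}
For every $y\in M$,
\begin{equation*}
-\log\mu_1(y)\leq C+\limsup_{t\to0}\Bigl(2\log t+\int_t^1J_y(s)\dd s\Bigr).
\end{equation*}
\end{lemma}

\begin{proof}
Fix $y$, put $a=\mu_1(y)$, and consider
\begin{equation*}
u(x,s)=p_s(x,y)\log\frac{p_s(x,y)}a-p_s(x,y)+a\geq0.
\end{equation*}
Then $u(o,1)=0$ and $(\partial_s-\Delta)u=-pb$. Let $\Omega\ni o$ be a smooth
precompact domain with Dirichlet heat kernel $p^\Omega$. Duhamel's formula and
the maximum principle give
\begin{equation*}
0=u(o,1)\geq\int_\Omega p^\Omega_{1-t}(o,\cdot)\,u(\cdot,t)
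-\int_t^1\int_\Omega p^\Omega_{1-s}(o,\cdot)\,(pb)(\cdot,s)\dd s.
\end{equation*}
Let $\Omega$ exhaust $M$. Since $\int\mu_{1-t}\,(a-p_t(\cdot,y))=0$, monotone
convergence yields
\begin{equation*}
\av{\log p}_{t,y}-\log a\leq\int_t^1J_y(s)\dd s.
\end{equation*}
It remains to show that $\liminf_{t\to0}\av{\log(t^2p)}_{t,y}\geq-C$.

Put $z=d(\cdot,y)/\sqrt t$ and $k=t^{-2}(1+z)^{-5}$. The inequality
$p\log(p/k)\geq-k$ gives
\begin{equation*}
-p\log(t^2p)\leq G:=k+5p\log(1+z).
\end{equation*}
Fix a small normal coordinate ball $B=B_\varrho(y)$ on which the volume form is
at most twice the Euclidean one, and on which $\mu\leq2a$ for small $t$. By
\eqref{eq:moments} we have $\int pz\dd x\leq C$, so $\int_B\mu G\leq Ca$.

The functions $\mu_s$, $\frac12\leq s\leq1$, are bounded on $M$ by a finite
constant $K$. This follows from the local mean value inequality near $o$,
applied to the solutions $p_s(\cdot,x)$ of mass one. Hence
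\begin{equation*}
\int_{M\setminus B}\mu G\leq\varrho^{-5}\sqrt t
+CK\sup_{z\geq\varrho/\sqrt t}\frac{\log(1+z)}{z}\longrightarrow0
\qquad(t\to0).
\end{equation*}
Dividing by $a$ completes the proof. The constants $\varrho$ and $K$ are not
universal, but they disappear in the limit.
\end{proof}

\section{Proof of the main theorem}\label{sec:main-proof}

\begin{proof}[Proof of Theorem~\ref{thm:heat}]
Define the nonnegative function
\begin{equation*}
Q(y)=\int_0^{t_0}\bigl(J_y(t)-2/t\bigr)_+\dd t+\int_{t_0}^1J_y(t)\dd t.
\end{equation*}
For $t<t_0$ we have $2\log t+\int_t^1J_y\leq2\log t_0+Q(y)$, so
Lemma~\ref{lem:entropy} gives $\mu_1\geq ct_0^{-2}e^{-Q}$. By
Lemma~\ref{lem:small} and Proposition~\ref{prop:large},
$\int Q\mu_1\leq\log(1/t_0)+C$. Jensen's inequality now gives
\begin{equation*}
p_2(o,o)=\int\mu_1^2\geq ct_0^{-2}\exp\Bigl(-\int Q\mu_1\Bigr)
\geq\frac c{t_0}\geq c\kappa(1).
\end{equation*}
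The metric $T^{-1}g$ satisfies the same hypotheses, with potential $Tq$ and
admissible function $T\kappa(\sqrt T\,\cdot)$. Thus
$T^2p_{2T}(o,o)\geq cT\kappa(\sqrt T)$ for every $T>0$. Take $T=t/2$ and use
that $\kappa$ is nonincreasing.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $o\in M$, and let $r_0$ be the value of $r$ at its image. Along $M$ we
have $r\leq r_0+d_M(o,\cdot)$. The function $\kappa(r_0+\cdot)$ is admissible
and satisfies the divergence condition in \eqref{eq:hypotheses}. After
replacing $\kappa$ by it, Lemma~\ref{lem:gauss} gives \eqref{eq:spectral} and
\eqref{eq:scalar} on $M$.

If $n=4$, apply Theorem~\ref{thm:heat} to $M$. If $n=3$, apply it to
$M\times\R$, with $q$ pulled back from $M$. Stability passes to the product by
Fubini's theorem, and \eqref{eq:scalar} does because $\kappa$ is nonincreasing.
The heat kernel of the product on the diagonal is $(4\pi t)^{-1/2}p_t(o,o)$.
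In both cases,
\begin{equation*}
p_t(o,o)\geq c\,\kappa(\sqrt t)\,t^{-(n-2)/2},
\end{equation*}
and therefore
\begin{equation*}
\int_1^\infty p_t(o,o)\dd t\geq c\int_1^\infty\kappa(s)s^{3-n}\dd s=\infty.
\end{equation*}
Divergence of this integral is equivalent to parabolicity, and to the vanishing
of the capacity of every compact set \cite[Theorem~5.1]{Grigoryan}. Thus
\eqref{eq:stability} gives $\int_Kq=0$ for each compact $K\subset M$. Both
$|A|^2$ and $\overline{\Ric}(\nu,\nu)$ are nonnegative, so both vanish.
\end{proof}

\section{The counterexample construction}\label{sec:counterexample}

In this section, constants may depend on the example. We use three standard
facts (see \cite{Grigoryan,LY}). A complete noncompact manifold with
$\Ric\geq0$ is nonparabolic if $\int_1^\infty s\Vol(B_s)^{-1}\dd s<\infty$.
Nonparabolicity is invariant under bi-Lipschitz changes of metric. On a
nonparabolic manifold, every compact set $K$ satisfies
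\begin{equation}\label{eq:hardy}
\int_K\phi^2\leq C_K\int|\nabla\phi|^2,\qquad\phi\in C_c^\infty.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:counterexample}]
\emph{Step 1: A convex graph.}
Use coordinates $(x,z,t)\in\R^3\times\R^{n-3}\times\R$, and set
\begin{equation*}
f(x)=
\begin{cases}
(1+|x|^2)^{1/(1+\varepsilon)},&n=3,\\
\exp\bigl((1+|x|^2)^{1/(1+\varepsilon)}\bigr),&n=4.
\end{cases}
\end{equation*}
Since $\varepsilon<1$, the function $\Phi(x,z)=f(x)+\sqrt{1+|z|^2}$ has
positive definite Hessian on $\R^n$. Choose a smooth even convex function
$\beta$ with bounded derivative and with $\beta(t)=t^4$ for $|t|\leq1$. Choose
also $0\leq\chi\in C_c^\infty(\R^n\times(-1,1))$, even in $t$, with
$\chi(0)>0$. For small $\delta>0$, put
\begin{equation*}
\Phi_\delta=\Phi(x,z)+\beta(t)+\delta t^2\chi.
\end{equation*}
On the support of $\chi$, the $(x,z)$-block of the Hessian is at least a fixed
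positive multiple of the identity, and the mixed entries are $O(\delta|t|)$.
Since $\partial_t\chi=O(|t|)$, we also have
$\partial_t^2\Phi_\delta\geq11t^2+2\delta\chi$ there. So $\Phi_\delta$ is
convex for small $\delta$, with positive definite Hessian at the origin. Its
graph $X\cong\R^{n+1}$ is complete, has $\overline{\Sec}\geq0$, and has
$\overline{\Sec}>0$ near the origin.

\smallskip\noindent\emph{Step 2: Scalar curvature.}
Off the support of $\chi$ and for $x\neq0$, the plane $x^\perp\subset\R^3$ has
sectional curvature
\begin{equation*}
\frac{|\nabla f|^2}{|x|^2\,(1+|\nabla\Phi_\delta|^2)}\geq\frac c{1+|x|^2},
\end{equation*}
because $|\nabla f|\geq c\min\{|x|,1\}$ and
$|\nabla\Phi_\delta|\leq|\nabla f|+C$. On the support of $\chi$, strict
convexity in $x$ gives $\overline R>0$. Hence $\overline R\geq c/(1+|x|^2)$
everywhere. The distance in $X$ from the origin satisfies
$r\geq\Phi_\delta-\Phi_\delta(0)\geq f(x)-f(0)$, and \eqref{eq:example-decay}
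follows.

\smallskip\noindent\emph{Step 3: Stability.}
The hypersurface $\Sigma=\{t=0\}$ is fixed by the isometry $t\mapsto-t$, so it
is totally geodesic. It is the graph of $\Phi$ and does not depend on $\delta$.
As $\sqrt{1+|z|^2}$ has bounded gradient, $\Sigma$ is bi-Lipschitz to the
product of the graph of $f$ with $\R^{n-3}$. On the graph of $f$, the distance
from the vertex is comparable to $f(x)$ for large $|x|$, and the distance
spheres have area $4\pi|x|^2$. Large balls in the product therefore have volume
comparable to $s^{2+\varepsilon}$ if $n=3$, and to
$s^2(\log s)^{1+\varepsilon}$ if $n=4$. Thus $\Sigma$ is nonparabolic.

Along $\Sigma$, the normal $\nu=\partial_t$ is a principal direction of
$X\subset\R^{n+2}$, with principal curvature
$2\delta\chi(1+|\nabla\Phi|^2)^{-1/2}$. The other principal curvatures do not
depend on $\delta$. Hence $q=\overline{\Ric}(\nu,\nu)$ is $\delta$ times a fixed
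compactly supported function. By \eqref{eq:hardy}, $\Sigma$ is stable for small
$\delta$, which we now fix.

\smallskip\noindent\emph{Step 4: A nonzero second fundamental form.}
We apply the deformation of Hong--Wang \cite[Proposition~7.1]{HW}, written here
in dimension $n$. In Fermi coordinates near the origin, $\bar g=ds^2+g_s$. For
any metric of this form, the slice $s=0$ has
\begin{equation*}
A=\tfrac12\partial_sg_s,\qquad
q=-\tfrac12\tr_{g_0}\partial_s^2g_s+2|A|^2.
\end{equation*}
Let $T\not\equiv0$ be a trace-free symmetric tensor on $\Sigma$, and let
$\zeta(s)$ be a cutoff equal to $1$ near $0$. Choose them so that $\zeta T$ has
compact support in the part of the Fermi chart where $\overline{\Sec}>0$.
Replace $g_s$ by
\begin{equation*}
g_s+\zeta(s)\Bigl(2sT+\frac2ns^2|T|^2g_0\Bigr).
\end{equation*}
The induced metric of $\Sigma$ stays the same, and now $A=T$. The potential $q$
changes by $-2|T|^2+2|T|^2=0$. So $\Sigma$ is still complete, minimal, and
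stable, and $A\not\equiv0$. If $T$ is small in $C^2$, the sectional curvature
remains positive on the compact set where the metric was changed. Completeness,
$\overline{\Sec}\geq0$, and \eqref{eq:example-decay} with a smaller constant
therefore persist.
\end{proof}

\end{document}
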